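# Finite-dimensional Nichols algebras over non-solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a complex Yetter–Drinfeld module over a finite non-solvable group, supported on a conjugacy class that generates the group. We prove that its Nichols algebra is finite-dimensional only in the two known cases, which come from the transpositions of $S_5$. This was the last open case in the classification of finite-dimensional complex Nichols algebras over finite groups. It implies the conjecture that a finite-dimensional pointed Hopf algebra over a non-abelian finite simple group is a group algebra.

## 1. Introduction

Majid [Ma] studies the Woronowicz exterior algebra $\Lambda_w(X)$ of a conjugacy class $X$ in a finite group. It has a volume form when it is finite-dimensional. He treats transpositions and proposes to extend the theory to other classes and cocycles. The resulting algebras are Nichols algebras $\mathcal B(V)$ of Yetter–Drinfeld modules. Deciding which are finite-dimensional is also the central step in classifying pointed Hopf algebras.

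One may assume that $V$ is braid-indecomposable and that its support generates the group. The following was known.

- The abelian case was solved by Heckenberger [He].
- The non-abelian case with at least two simple summands was solved by Heckenberger and Vendramin [HV].
- The case of one summand over a solvable group was solved by Andruskiewitsch, Heckenberger and Vendramin [AHV], following [HMV].
- Over non-solvable groups there are two known examples, both of dimension $8294400$. They are the Fomin–Kirillov algebra $\mathcal E_5$ and Majid's $\Lambda_5$. The transpositions of $S_n$, $n\ge6$, were recently excluded in [A+].
- A long series of papers, including [AFGV1, AFGV2, AC], addressed the conjecture that non-abelian simple groups have no examples. It remained open for $PSL_2(q)$ with $q\equiv3 \pmod 4$, the Steinberg groups, $Fi_{22}$, the Baby Monster and the Monster [AC].

We settle the whole non-solvable case.

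**Theorem 1.** *Let $G$ be a finite non-solvable group. Let $V$ be a Yetter–Drinfeld module over $\mathbb CG$ whose support is a conjugacy class generating $G$. If $\dim\mathcal B(V)<\infty$, then $G/Z(G)\cong S_5$, and $V$ is one of the two ten-dimensional braided vector spaces that give $\mathcal E_5$ and $\Lambda_5$.*

**Corollary 2.** *Let $G\not\cong S_5$ be a finite almost simple group, for example a non-abelian simple group. Every finite-dimensional complex pointed Hopf algebra with group of group-likes $G$ is isomorphic to $\mathbb CG$.*

**Corollary 3.** *Let $X$ be a conjugacy class generating a finite non-abelian group. Then $\Lambda_w(X)$ is finite-dimensional exactly when $X$ is one of nine racks: the transpositions of $S_3$, $S_4$ or $S_5$, the 4-cycles of $S_4$, a class of 3-cycles of $A_4$, $\mathrm{Aff}(5,2)$, $\mathrm{Aff}(5,3)$, $\mathrm{Aff}(7,3)$ or $\mathrm{Aff}(7,5)$.*

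We start from the idea of [HMV, AHV] that a finite-dimensional Nichols algebra can acquire very few new relations modulo a prime. The new tool is Proposition 4.1, which turns this into an exact numerical condition on braid orbits of triples. It applies even when all proper subracks are commutative. The link between relations and braid group cohomology appears in [KS], and the use of the modular group for cubic relations in [HLV].

The proof uses the classification of finite simple groups and published tables. It needs no new machine computation.

## 2. Notation and quoted results

Write $V=\bigoplus_{x\in X}V_x$, with braiding $c(v\otimes w)=xw\otimes v$ for $v\in V_x$. Then $\mathcal B^n(V)=V^{\otimes n}/\ker\Omega_n$, where $\Omega_n$ is the quantum symmetrizer.

Put $\sigma=-c$. The braid group acts on $V^{\otimes n}$ through $\sigma$, and on $X^n$ through $(x,y)\mapsto(xyx^{-1},x)$. Each orbit $\mathcal O\subset X^n$ gives a summand $V_{\mathcal O}$ of $V^{\otimes n}$. Let $\ell(x,y)$ be the size of the orbit of $(x,y)$. Nichols algebras of braided subspaces embed in $\mathcal B(V)$.

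**(Q1)** [HV] Over any field, let $U_1,\dots,U_k$, $k\ge2$, be absolutely simple Yetter–Drinfeld modules whose supports generate a non-abelian group $H$. Join $i$ and $j$ when $c^2\ne1$ on $U_i\otimes U_j$. Suppose this graph is connected and $\dim\mathcal B(\bigoplus U_i)<\infty$. Then every support has at most four elements, and at most one has more than two. If $k=2$, then $H$ is solvable.

**(Q2)** [AHV] Let $V$ be supported on a generating class $Y$ of a finite group $K$ whose solvable radical properly contains its hypercentre. Suppose $\dim\mathcal B(V)<\infty$. Then $Y$ is one of the eight racks of Corollary 3 other than that of $S_5$. It embeds in $K/Z(K)$, which is $S_3$, $A_4$, $5{:}4$, $7{:}6$ or $S_4$. Each $V_y$ is a line on which $y$ acts by $-1$, except for a second module in the $A_4$ case, where $y$ acts with order 3. The $A_4$ example with scalar $-1$ has dimension 72, but dimension 36 in characteristic 2 [GHV].

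**(Q3)** [A+] If the support is the rack of transpositions of $S_6$, then $\dim\mathcal B(V)=\infty$.

**(Q4)** [AFGV1] If the support maps onto a rack of type D, then $\dim\mathcal B(V)=\infty$. We use this only through the lists quoted in §6.1.

Group names and data on small and sporadic groups are from [At]. For groups of Lie type we use [GLS].

## 3. Reduction modulo primes

From now on $G$, $V$ and $X=\operatorname{supp}V$ are as in Theorem 1, with $\dim\mathcal B(V)<\infty$. The kernel of the action on $V$ is central, so we may assume $G\subset GL(V)$. Put $Z=Z(G)$ and $\bar G=G/Z$. Let $G^\infty$ be the last term of the derived series.

Fix a prime $r$. Choose a graded $G$-stable lattice $V_R$ over a discrete valuation ring $R$ of a number field, with residue characteristic $r$. Let $\mathbb F$ be an algebraic closure of the residue field. Let $A$ be the reduction to $\mathbb F$ of the $R$-subalgebra of $\mathcal B(V)$ generated by $V_R$. It is a braided Hopf algebra of the same dimension as $\mathcal B(V)$, and it maps onto $\mathcal B(V_{\mathbb F})$.

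**Lemma 3.1.** (a) *$V_{\mathbb F}$ is simple. Primitive elements of $A$ of degree at least 2 have central support and are fixed by $G^\infty$.*

(b) *$Z$ consists of scalars, and $\bar G$ has trivial solvable radical.*

*Proof.* (a) Let $P$ be the space of primitives. Let $U$ be a composition factor of $V_{\mathbb F}\subset P$, and let $W$ be any other term in the list of composition factors of $P$. Filtering by powers of $P$, and then by a composition series, shows that $\mathcal B(U\oplus W)$ is finite-dimensional.

Since $U$ has support $X$, (Q1) gives $c^2=1$ on $U\otimes W$. For $u\in U_x$ and $w\in W_g$ we have $c^2(u\otimes w)=xgx^{-1}u\otimes xw$. So $g$ is central and every $x\in X$ acts on $W$ as a scalar. In particular $W$ is not a factor of $V_{\mathbb F}$. The perfect group $G^\infty$ acts unipotently on the higher primitives, hence trivially.

(b) By (a), $V$ is simple, so $Z$ consists of scalars. Let $a$ be an $r$-element of the second centre. The group $O_r(Z)$ acts trivially on $V_{\mathbb F}$, and the proof of (a) applies over $G/O_r(Z)$, where $a$ is central. Hence $a$ is a scalar on $V_{\mathbb F}$. It therefore fixes $X$ pointwise, so $a\in Z$. Thus $Z$ is the hypercentre, and (Q2) gives the claim. ∎

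Consequently each $x\in X$ acts on $V_x$ by the same scalar $\lambda\neq1$.

**Lemma 3.2.** *The rank of $\Omega_n$ on $V_{\mathcal O}$ is unchanged modulo every prime in each of these cases: the entries of a tuple in $\mathcal O$ generate a solvable group; $n=2$; or $n=3$ and the product of the entries is not central.*

*Proof.* In the first case take a counterexample with $n$ minimal. The kernel of $A\to\mathcal B(V_{\mathbb F})$ in the summand of $\mathcal O$ is nonzero and primitive. So $G^\infty$ stabilizes $\mathcal O$, and normalizes the solvable group generated by the entries. For an entry $x$, the group $[G^\infty,x]$ is then solvable and normal in $G^\infty$, hence central. This is impossible by Lemma 3.1(b).

A pair with central product commutes, so it belongs to the first case. In the remaining cases a drop in rank gives a primitive with non-central support. ∎

**Lemma 3.3.** *Suppose $\dim V_x=1$.*

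(a) *If the scalar $\sigma^{\ell(x,y)}$ on $V_x\otimes V_y$ has prime-power order, it equals 1.*

(b) *$\lambda$ has prime order. If $x\neq y$ commute, then $c^2=1$ on $V_x\otimes V_y$.*

(c) *If $X$ contains the rack of $A_4$, then $\lambda$ has order 3.*

*Proof.* (a) The operator $\Omega_2=1-\sigma$ is singular on the orbit exactly when this scalar is 1.

(b) The dimension of $\mathcal B(V_x)$ is the order of $\lambda$. If this is composite, the dimension drops modulo a prime divisor.

Now suppose $c^2=\xi\ne1$ on $V_x\otimes V_y$. The rank two table of [He] has three connected diagrams with equal vertex labels.

- If $\xi=\lambda^{-1}$, we contradict (a).
- If $\lambda=-1$, the dimension is $4\operatorname{ord}\xi$. By (a), $\operatorname{ord}\xi$ is not a prime power, so the dimension drops modulo an odd prime divisor.
- If $\xi$ has order 12 and $\lambda=-\xi^2$, the diagram becomes of Cartan type $A_2$ modulo 2, and the dimension drops to 27.

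(c) This follows from (Q2) and Lemma 3.2. ∎

**Lemma 3.4.** *Suppose $\dim V_x=1$. In (a)–(c), the $x_i$ are distinct commuting elements of $X$.*

(a) *If $(x_1^{-1}x_2)^k\in Z$, then $\lambda^{2k}=1$.*

(b) *If $x_1x_2\in x_3x_4Z$, then $\lambda=-1$.*

(c) *If $x_1\cdots x_e=\zeta\in Z$, then $\zeta^e=\lambda^e$.*

(d) *Let $\bar x$ have order $n$. If $\bar x^j$ is conjugate to $\bar x$, where $j$ has multiplicative order at least 4 modulo $n$, then $\lambda=-1$.*

(e) *Let $a\in G$ have order $r\in\{2,3\}$ modulo $Z$. Suppose $a$ has $k$ orbits in $X$, each consisting of $r$ commuting elements with the same product $\zeta\in Z$. If $\lambda$ has odd order different from $r$, then $k\le1$, or $k=2$ and $\lambda^3=1$.*

*Proof.* Let $\chi(\varepsilon_i,\varepsilon_j)$ be the scalar by which $x_i$ acts on $V_{x_j}$. Extend $\chi$ to a bicharacter of $\bigoplus\mathbb Z\varepsilon_i$. By Lemma 3.3(b), $\chi(u,u)=\lambda^{u\cdot u}$. If $\prod x_i^{u_i}=\zeta\in Z$, then $\chi(u,v)=\zeta^{\sum v_i}$. This gives (a), (b) and (c).

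For (d), let $x_i\in X$ lift $\bar x^{j^i}$. The vectors $u^{(i)}=j\varepsilon_i-(1+j)\varepsilon_{i+1}+\varepsilon_{i+2}$ have coordinate sum zero and give central elements. Since $u^{(0)}\cdot u^{(2)}$ is $j$ or $2j$, we get $\lambda^{4j}=1$. Also $\lambda^{2n}=1$ by (a). Hence the prime order of $\lambda$ is 2.

For (e) we use the method of [A+]. Work in characteristic $r$ over $G/O_r(Z)$, where we may take $a$ of order $r$. Semisimplification along $\langle a\rangle$ is a braided monoidal functor that kills free $\langle a\rangle$-modules. It turns $A$ into a finite-dimensional braided Hopf algebra.

For each of the $k$ orbits, the product of its $r$ basis vectors spans a trivial direct summand of $A$. Its reduced coproduct lies in a free module, because $a$ permutes the nonempty proper subsets of the orbit freely. We obtain $k$ independent primitives. By (c), their braiding is $\lambda^r$ times the flip. This is of Cartan type with all off-diagonal entries $2-\operatorname{ord}\lambda$. Over any field such a Cartan matrix must be of finite type [HS], which gives (e). ∎

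## 4. Cubic relations

In this section $\dim V_x=1$ and $\lambda=-1$. A dot denotes the diagonal action of $G$. On $V_x\otimes V_y$, the operator $\sigma^2$ is the action of $xy$. If a triple has product $g$, then
$$\sigma_1\sigma_2(v_1\otimes v_2\otimes v_3)=-gv_3\otimes v_1\otimes v_2 .$$
So the central braid $\tau=(\sigma_1\sigma_2)^3$ acts by $\mathbf v\mapsto-(g\cdot\mathbf v)$.

Let $\mathcal O\subset X^3$ be an orbit with non-central product. Let $m$ be the order of $\tau$ on $\mathcal O$. The group $B_3/\langle\tau\rangle=PSL_2(\mathbb Z)$ acts transitively on $\mathcal O/\langle\tau\rangle$, which has size $\mu=|\mathcal O|/m$.

The $\sigma_1$-orbits on this set are the *cusps*. A triple $(x,y,z)$ over a cusp of width $d_j$ has $\ell(x,y)=\alpha_jd_j$ for some $\alpha_j\mid m$. For an elliptic point, let $\alpha_j\in\{2,3\}$ be its order.

Let $\Gamma\subset B_3$ be the stabilizer of a triple. It acts on the corresponding line by a character $\kappa$. Lift the standard presentation of a subgroup of $PSL_2(\mathbb Z)$. Then $\Gamma$ has generators $a_i,b_i$ $(i\le\gamma)$, one generator $e_j$ for each cusp and elliptic point, and the central generator $f=\tau^m$. The relations are
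$$\prod[a_i,b_i]\prod e_j=f^{\beta_0},\qquad e_j^{\alpha_j}=f^{\beta_j}\quad(j\text{ elliptic}).$$
At a cusp there is an integer $\beta_j$ such that $s_j=e_j^{\alpha_j}f^{-\beta_j}$ is conjugate to $\sigma_1^{\alpha_jd_j}$.

**Proposition 4.1.** *Suppose $\kappa(f)=\kappa(e_1)=1$ and $\alpha_1>1$. Then the $\alpha_j$ are pairwise coprime, and*
$$\mu\prod_j\alpha_j=6m .$$

*Proof.* Let $E$ be $V_{\mathcal O}$ or one of its reductions. We have $\Omega_3=D(1-\sigma_2)$ with $D=1-\sigma_1+\sigma_2\sigma_1$. If $Dv=0$, then $v=(1-\sigma_2)\sigma_1v$. Hence $\dim\ker\Omega_3=\dim E^{\sigma_2}+\dim\ker D$.

Evaluation at $\sigma_2$ identifies $\ker D$ with the cocycles $B_3\to E$ that vanish on $\sigma_1$. Therefore
$$\dim\ker\Omega_3=2\dim E^{\sigma_1}-\dim E^{B_3}+\dim\ker\big(H^1(B_3,E)\to H^1(\langle\sigma_1\rangle,E)\big).$$
Let $\mathcal Z$ be the space of $\kappa$-twisted cocycles $\varphi$ on $\Gamma$ that restrict to coboundaries on every $\langle s_j\rangle$. By Shapiro's lemma, the last two terms above add up to $\dim\mathcal Z-1$. By Lemma 3.2, $\dim\mathcal Z$ is the same in every characteristic.

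Suppose $\kappa\ne1$, and let $J=\{j:\kappa(e_j)\ne1\}$. In characteristic zero, centrality of $f$ forces $\varphi(f)=0$. For $j\notin J$ the condition at $j$ is $\alpha_j\varphi(e_j)=0$.

For $j\in J$ there is no condition, in any characteristic, once $\varphi(f)=0$. Indeed, if $\kappa(e_j)^{\alpha_j}=1$, then $\sum_{i<\alpha_j}\kappa(e_j)^i=0$. Otherwise $\kappa(s_j)\ne1$, and this persists modulo every prime by Lemma 3.3(a).

The long relation imposes one nontrivial equation. So $\dim\mathcal Z=2\gamma+|J|-1$ in characteristic zero. Modulo a prime dividing $\alpha_1$, the value $\varphi(e_1)$ becomes an extra variable, so $\dim\mathcal Z\ge2\gamma+|J|$. This contradiction proves $\kappa=1$.

Now $\mathcal Z$ consists of the homomorphisms from $H=\Gamma^{\rm ab}/\langle s_j\rangle$ to the field, so $H$ is torsion-free. We compute as for the homology of a Seifert manifold. The exponent sum of braids takes $f$ to $6m$ and $e_j$ to $d_j+6m\beta_j/\alpha_j$, where $d_j=0$ at elliptic points. Thus $6m(\beta_0-\sum\beta_j/\alpha_j)=\mu$.

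The square relation matrix of $H$ in the variables $e_j,f$ therefore has determinant $\pm\mu\prod\alpha_j/6m$. This must be $\pm1$. If a prime divided two of the $\alpha_j$, the two corresponding columns would agree modulo that prime. ∎

**Lemma 4.2.** *Let $x,y,z\in X$, and let $n$ be the order of $\bar z$. Suppose that*

$(*)$ *no non-central power of $z$ commutes with $y$.*

*Then neither of the following can hold.*

(a) *$n\ge5$, $x=zt$ and $y=tz$, where $t^2=\zeta\in Z$ and $\zeta^n$ is 1 or has prime-power order.*

(b) *$n$ is odd and $xy=(-z)^j$, where $j$ is prime to $n$ and $j\not\equiv-1,-2\pmod n$.*

*Proof.* Note that $z^n=(-1)^n$. Put $j=2$ in case (a). Let $\mathbf v$ span $V_x\otimes V_y\otimes V_z$. We first show that $\sigma_1^{\ell(x,y)}$ fixes $\mathbf v$, and that $\tau\mathbf v\in\langle\sigma_1\rangle\mathbf v$.

In (a), take $w\in V_y$. From $tzw=-w$ we get $-tw=\zeta zw$. Hence $\sigma(zw\otimes w)=\zeta\,(z\cdot(zw\otimes w))$. So $\sigma_1\mathbf v=-\zeta\,(z\cdot\mathbf v)$ and $\tau\mathbf v=\sigma_1^3\mathbf v$. Here $\ell(x,y)=n$ and $\sigma_1^n\mathbf v=\zeta^n\mathbf v$. Lemma 3.3(a) gives $\zeta^n=1$.

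In (b), put $z_0=-z$. Then $\sigma_1^2\mathbf v=z_0^j\cdot\mathbf v$ and $\tau\mathbf v=z_0^{j+1}\cdot\mathbf v$. Here $\ell(x,y)\in\{n,2n\}$ and $\sigma_1^{2n}\mathbf v=\mathbf v$. Apply Lemma 3.3(a) again.

The product $g\in z^{j+1}Z$ is not central. The cusp of $(x,y,z)$ has $\alpha_1=m>1$, and Proposition 4.1 applies. So $\mu\mid6$, and every other cusp has $\alpha_j=1$.

The triple $(y,z,g^{-1}xg)$ lies over a different cusp, since its third entry does not commute with $g$. That cusp has width $\ell(y,z)\ge3$. Hence $\mu=6$, and there are no elliptic points. A torsion-free subgroup of index 6 with more than one cusp is conjugate to $\Gamma(2)$ or $\Gamma_0(4)$, with widths $2,2,2$ or $4,1,1$. So ours is $\Gamma_0(4)$, and the first cusp has width 1.

Thus $\sigma_1$ acts on $(x,y,z)$ as conjugation by some $h\in\langle g\rangle$. This gives $x=hyh^{-1}$ and $h^2\in z^jZ$.

For $\Gamma_0(4)$, the element $\sigma_2^2$ interchanges the two fixed points of $\sigma_1$. The second has $\alpha_j=1$, so the first two entries of $\sigma_2^2(x,y,z)$ are equal. This says $x=(yz)y(yz)^{-1}$, that is, $x=gyg^{-1}$. By $(*)$, $h\in gZ$. Hence $2(j+1)\equiv j\pmod n$, a contradiction. ∎

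**Lemma 4.3.** *Let $x=uh\in X$, with $u,h\in G$ and $u^3=1$. Let $m>1$ be the order of $\bar h$. Suppose that $3\nmid m$, that $(-h)^m=1$, and that no non-central power of $h$ commutes with $x$. Then, for the orbit of $(x,h^{-1}xh,h^{-2}xh^2)$, the lengths $\ell=\alpha_jd_j$ of the cusps add up to at most $2m$.*

*Proof.* The product of the triple is $h^3$. For $\mathbf v=v\otimes h^{-1}v\otimes h^{-2}v$ with $v\in V_x$, we have $\sigma_1\sigma_2\mathbf v=-(h\cdot\mathbf v)$. If $3k\equiv1\pmod m$, then $\sigma_1\sigma_2\tau^{-k}$ fixes $\mathbf v$. So Proposition 4.1 applies to an elliptic point with $\alpha_1=3$. The sum is at most $\mu\prod_{\rm cusps}\alpha_j\le2m$. ∎

We record one more formula. If $xyx=yxy$, $s=xy$ and $v\in V_x$, then
$$\sigma^3(v\otimes sv)=s^3v\otimes sv.\tag{4.1}$$

## 5. Reduction to almost simple groups

We prove Theorem 1 by induction on $\dim V$. In §§5–6 we work in $\bar G$ and keep the letters $x$ and $X$ for their images. Let $n$ be the order of $x$ in $\bar G$.

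**Lemma 5.1.** *Let $M<\bar G$ be a proper subgroup containing $x$, and put $N=\langle x^M\rangle$. One of the following holds.*

**Type I.** *$|x^N|\le2$. Then $N$ is nilpotent and $x^2\in Z(N)$.*

**Type II.** *$N$ is the commuting product of the $M$-conjugates of $K=\langle x^N\rangle$. The class $x^N$ is one of the racks of Corollary 3 and embeds in $K/Z(K)\in\{S_3,A_4,5{:}4,7{:}6,S_4,S_5\}$. Moreover $\dim V_x=1$. The scalar $\lambda$ has order 3 for $A_4$ and is $-1$ otherwise.*

*Proof.* Argue in the preimage of $M$. The $N$-classes in $x^M$ all have the same size. If this is at least 3, they commute pairwise, by (Q1) applied to a connected component of their non-commutation graph. So each is a generating class of the group it generates. Now use (Q2), Lemma 3.3(c) and induction. ∎

**Lemma 5.2.** *Let $Y_1,Y_2\subset X$ be distinct classes of $\langle Y_1,Y_2\rangle$ that do not commute. Then both have at most four elements, and one has at most two.*

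*Proof.* A minimal subrack of the support in $G$ that maps onto $Y_1\cup Y_2$ consists of two classes of the group it generates. Apply (Q1). ∎

These lemmas have three consequences.

**(C1)** Suppose $x$ acts nontrivially on a quasisimple subgroup $J$, with $J\langle x\rangle\ne\bar G$. Then $J/Z(J)\cong A_5$ and $x$ acts as a transposition.

**(C2)** If $n$ is odd and $\lambda=-1$, any two elements of $X$ lying in a proper subgroup commute.

**(C3)** If $x^{12}\ne1$, then $x$ lies in a unique maximal subgroup. Indeed, $x^{12}$ commutes with $y\in X$ exactly when $\langle x,y\rangle\ne\bar G$. This is therefore an equivalence relation on $X$. Every proper overgroup of $x$ stabilizes the equivalence class of $x$.

**Proposition 5.3.** *Theorem 1 holds if $n=2$.*

*Proof.* Applied to dihedral subgroups, the lemmas show that products of two elements of $X$ have order at most 4. Join two elements when their product has order 3. Edges exist by the Baer–Suzuki theorem.

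Suppose $|xy|=4$ and $|yz|=3$. We claim $|xz|=4$. If $|xz|=2$, the three elements generate a quotient of $W(B_3)$ that violates Lemma 5.2.

Suppose $|xz|=3$, and put $y'=xyx$. The case just excluded, applied to $(y',x,z)$ and $(y',z,y)$, gives $|y'z|=3$. So $\langle y,z,y'\rangle\cong S_4$, with normal four-group $\langle i,i^z\rangle$, where $i=(xy)^2$. By symmetry, $x$ normalizes this four-group too. Thus $\langle x,y,z\rangle$ is a proper subgroup in which $x$ and $y$ are conjugate. This contradicts Lemma 5.1 and proves the claim.

Suppose some product has order 4. By the claim, the graph is disconnected. Some $x\in X$ then moves a component, and the claim shows that the component commutes with its image. This gives a subgroup $S_3\wr2$, contrary to Lemma 5.2.

So all products have order at most 3, and the graph is connected. Three elements with connected graph generate a quotient of a solvable Coxeter group. By Lemma 5.1 they generate $S_3$ or $S_4$. It follows that commuting elements in such an $S_4$ have commuting lifts in $G$. Hence any class of transpositions of $S_k$ inside $X$ lifts isomorphically to a subrack of the support.

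Choose such a class $Y$ with $k$ maximal. By (Q3), $k\le5$. If $Y\ne X$, take $v\notin Y$ adjacent to $Y$. It is adjacent to zero or two elements of each $S_3$ in $Y$, so its neighbours in $Y$ form a cut of $\{1,\dots,k\}$.

If one side of the cut is a point, we obtain $S_{k+1}$. Otherwise take $a,a'$ on one side and $b,b'$ on the other. Then $v,(aa'),(bb'),(ab)$ generate a quotient of the solvable group $W(D_4)$, with three distinct commuting elements in its generating class. This contradicts Lemma 5.1.

Thus $\bar G=S_5$, the support is the rack of transpositions, $\dim V_x=1$ and $\lambda=-1$. The braiding is determined by the scalar by which a disjoint transposition acts on $V_x$. By Lemma 3.3(b) this is $\pm1$, which gives the two known examples. ∎

From now on $n\ge3$, and we seek a contradiction.

**Lemma 5.4.** *Suppose a proper overgroup of $x$ has a quotient $H^t\langle x\rangle$, where $H\ne1$ and $x$ permutes the $t\ge2$ factors cyclically. If $t=2$, then $x^2$ centralizes $H$. If $t\ge3$, then $|H|\le3$.*

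*Proof.* In type I, $x^2$ centralizes $a^{-1}a^x$ for all $a\in H$. So $t=2$ and $x^2$ centralizes $H$.

In type II, at most six conjugates of $x$ fail to commute with $x$. With $c=|C_H(x^t)|$, this gives $|H|^t/c-c\le6$. The only further solution is $t=2$, $|H|=4$, $c=2$. There the quotient is nilpotent, so the image of $N$ is abelian, whereas six conjugates do not commute with $x$. ∎

**Proposition 5.5.** *$\bar G=L\langle x\rangle$ is almost simple with socle $L$.*

*Proof.* Let $L^t$ be a minimal normal subgroup. Suppose $L^t\langle x\rangle\ne\bar G$. By Lemma 5.1, $x$ acts as a transposition on one factor $A_5$ and centralizes the others, so $t=1$. There is then a second minimal normal subgroup of the same kind. So $x$ inverts a subgroup $3^2$, contrary to Lemma 5.1.

Hence $\bar G=L^t\langle x\rangle$. Suppose $t\ge2$, and put $C=C_L(x^t)$. A non-abelian simple group has no fixed-point-free automorphism [Ro], so $C\ne1$.

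If $t\ge3$, let $H$ be the normalizer in $L$ of a subgroup of prime order of $C$. Burnside's transfer theorem gives $|H|>3$, contrary to Lemma 5.4.

If $t=2$, then $C\ne L$ because $n>2$. By Lemma 5.4, $C$ contains the normalizer in $L$ of each of its nontrivial subgroups. Sylow's theorem then shows that $C$ meets each of its other conjugates trivially. So $L$ is a Frobenius group, which is absurd. ∎

In particular, $G'$ is a perfect central extension of $L$.

## 6. The remaining classes

**Proposition 6.1.** *One of the following holds. In each case $C_{\bar G}(x)$ is cyclic.*

1. *$L=L_2(p)$ and $n=p\ge5$ is prime.*
2. *$L=L_2(q)$, $q\ge5$, and $x$ lies in a nonsplit torus of $PGL_2(q)$.*
3. *$(\bar G,n)$ is $(M_{10},8)$, $(L_2(25).2_3,12)$ or $(Sz(8).3,15)$.*
4. *$n\ge5$ is odd, and $x$ is a regular element of one of these cyclic maximal tori:*
   - *a Singer torus of $PGL_\nu(q)$ or $PGU_\nu(q)$, with $\nu$ an odd prime and $x^\nu\ne1$;*
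   - *a torus of order $\Phi_{12}(q)$ in ${}^3D_4(q)$;*
   - *a torus of order $\Phi_d(q)$ in $E_8(q)$, with $d\in\{15,20,24,30\}$;*
   - *a torus of $Sz(q)$, ${}^2G_2(q)$ or ${}^2F_4(q)$ whose order divides $\Phi_4(q)$, $\Phi_6(q)$ or $\Phi_{12}(q)$ respectively.*
5. *$L=A_p$ and $n=p\ge11$ is prime.*
6. *$L=J_1$ with $n=15,19$; $M_{23}$ with $n=23$; $J_4$ with $n=29,37,43$; $Ly$ with $n=37,67$; $Fi_{24}'$ with $n=29$; $\mathbb B$ with $n=47$; or $\mathbb M$ with $n=41,47,59,71$.*

The proof occupies this section.

### 6.1. Alternating and sporadic groups

We treat $A_5$ and $A_6$ as $L_2(5)$ and $L_2(9)$. In degree at least 7, the classes of order at least 3 not shown to be of type D in [AFGV1] have cycle type $(1^k,3)$, $(2^2,3)$, $(1,p)$ or $(p)$. The first three violate (C1). So does a 7-cycle, which lies in $L_3(2)$. This leaves case 5.

For sporadic groups, the Tits group and their automorphism groups, the tables of [AFGV2, FV] leave only involutions and classes of the following kinds.

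- Classes in case 6.
- Elements of order 8 in $M_{11}$, order 16 or 32 in $\mathbb B$ or $\mathbb M$, and order 27 in $Fi_{24}'$. The corresponding Sylow subgroups lie in more than one maximal subgroup, contrary to (C3).
- Elements whose order is divisible by 2 or 3 and by a prime $r\ge11$. In these groups the centralizer of an element of order 2 or 3 has trivial $O_r$. This contradicts Lemma 5.1.
- Class 3A in $J_2$, $Suz$ and $Co_1$, elements of order 5 in $J_3$, and further elements of prime order at least 11. Each lies in a proper non-abelian simple subgroup, contrary to (C1). One can take $U_3(3)$ in $J_2$, $A_5$ in the other cases of order 3 or 5, and $M_{23}$ or $L_2(n)$ for the rest.

### 6.2. Groups of Lie type

Let $L=O^{p'}(\mathbf G^F)$, where $\mathbf G$ is adjoint simple of rank $l$ and Coxeter number $h$. We omit
$$L_2(4),\ L_3(2),\ L_4(2),\ U_4(2),\ Sp_4(2)',\ G_2(2)',\ {}^2G_2(3)',\ {}^2F_4(2)',$$
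since each is treated under another name.

Extend $x$ to a bijective endomorphism of $\mathbf G$ commuting with $F$. Together with $F$, it generates an abelian group $\mathcal A$ with $\mathcal A/\langle F\rangle=\langle x\rangle$ [GLS, §2.5]. So $\mathcal A=\langle\theta\rangle\times\langle\phi\rangle$, where $\theta$ is an algebraic automorphism of finite order and $\phi$ is a Steinberg endomorphism. Write $F\in\phi^k\langle\theta\rangle$.

On the character space of a stable torus, $\phi$ acts as $Qw$, with $Q>1$ real and $w$ of finite order. Here $Q^k=q$, or $Q^k=\sqrt q$ for Suzuki and Ree groups. If $k=1$ we take $\phi=F$.

We use two standard facts. First, $C_{\operatorname{Aut}L}(U)=Z(U)$ for the unipotent radical $U$ of a proper parabolic subgroup [GLS, §2.6]. Second, $O_p(C_L(s))=1$ for any $p'$-automorphism $s$. The second holds because the corresponding $\mathbf G^\theta$ is reductive, with component group of order prime to $p$.

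### 6.3. When $x$ normalizes a proper parabolic subgroup

Let $P$ be such a subgroup, with unipotent radical $U$, and put $M=P\langle x\rangle$. Write $x=su$ with $p'$-part $s$ and $p$-part $u$. Since $F^*(M)=O_p(M)$, type I forces $s=1$. In type II, $Z(K)$ is a $p$-group and $(p,K/Z(K),|s|)$ is one of
$$(2,S_4,1),\quad(2,A_4,3),\quad(3,S_3,2),\quad(5,5{:}4,4),\quad(7,7{:}6,6).$$

**Type II does not occur.** Suppose first that $s\ne1\ne u$. On $C_{\bar G}(s)$ the element $x$ acts as a $p$-element. Type II for that subgroup would give a different value of $\lambda$ from the one given by $M$. So $u\in O_p(C_{\bar G}(s))$, and $u$ centralizes $C_L(s)$. Also $u$ centralizes $K\supset[U,s]$. Hence $u$ centralizes $U$, so $u\in L$. Then $u\in O_p(C_L(s))=1$, a contradiction.

Otherwise $p\ne3$, since $n\ge3$. Put $b=x$ if $u=1$. If $s=1$, let $b\in K'\le L$ have order 3. As $[U,b]\le K$, the index $|U:C_U(b)|$ is 4 for $p=2$ and is $p$ otherwise.

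We check that $b$ is inner-diagonal when $b=x$. The index equals $Q^{k\dim\mathbf U-\dim\mathbf U^\theta}$.

- Let $p\ge5$. If $k\geq2$, the formula forces $n=2$. If $k=1$, then $x$ has exactly one nontrivial eigenvalue on $\operatorname{Lie}\mathbf U$, of order at least 4. So it fixes every root of $\mathbf U$ and is inner-diagonal.
- Let $p=2$. Triality gives index at least 16. The case $k=3$ forces $L=L_2(8)$, and then $x$ lies in a forbidden subgroup $7{:}3$.

Modulo $O_p(M)$, the element $b$ lies in an abelian normal subgroup. So it centralizes all simple factors of a Levi complement, except possibly $j\le l-1$ factors $A_1(2)$. Let $\rho$ be the number of positive roots that are nontrivial on $b$. Then either $\rho=1$ and $q\in\{4,5,7\}$, or $\rho=2+j$ and $q=2$.

In the first case $L=L_2(5)$ or $L_2(7)$. The classes of $x$ and $x^{-1}$ in the Borel subgroup contradict Lemma 5.2.

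In the second case, a pseudo-reflection in type $A_l$ has $\rho=l$ and $j\le1$. Any other element of order 3 has $\rho\ge2l-2$, and $\rho\ge5$ in types $B_3,C_3$. So $\mathbf G$ has type $A_{\le3}$, $B_2$ or $G_2$. Over $\mathbb F_2$ these groups are solvable or were omitted.

**The element $x$ is therefore a $p$-element.** Let $S$ be a Sylow $p$-subgroup of $\bar G$ containing $x$. Put $U=S\cap L$ and $B=N_L(U)$. For each proper $S$-stable parabolic $P\supset B$, we have shown that $X\cap PS\subset O_p(PS)$. So $P$ normalizes $X\cap S$. These parabolics cannot generate $L$, so $x$ is transitive on the nodes of the relative Dynkin diagram.

Also $x$ centralizes $B/U$. This leaves two possibilities: $L$ has relative rank one and $x\in U$; or $L=L_3(4)$ and $x\in U\gamma$, with $\gamma$ the graph automorphism.

In the latter case $\gamma$ inverts the abelian group $U_0=[U,\gamma]Z(U)$, so $x\notin U_0\gamma$. The torus is irreducible on $U/U_0$, so $N=\langle x^B\rangle$ covers $U/U_0$. Then $|x^N|\ge4$, contrary to type I.

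In rank one, $B$ is irreducible on $U/U'$ when $U$ is non-abelian. So $x\notin U'$ would give $N=U$ and $|x^N|\ge q>2$. Hence $p$ is odd, and we have the following cases.

- $x$ has order 3 in ${}^2G_2(q)$. It is conjugate into ${}^2G_2(3)$, contrary to (C1).
- $x$ is a transvection in $L_2(q)$ or $U_3(q)$ with $p\ge5$. It lies in a subgroup of type $A_1(p)$, so (C1) gives case 1.
- $x$ is a transvection and $p=3$. It lies in a subgroup of type $A_1(3)$, so $\lambda$ has order 3. If $x$ is real, this contradicts Lemma 5.2. Otherwise $L=L_2(3^f)$ with $f\ge3$ odd. Among the $(q-1)/2\ge13$ elements of $X\cap U$, two disjoint pairs have the same product. Their lifts commute because the Schur multiplier has order 2. This contradicts Lemma 3.4(b).

### 6.4. When $x$ normalizes no proper parabolic subgroup

By the Borel–Tits theorem, $x$ normalizes no nontrivial $p$-subgroup of $L$. Hence $\mathbf S=(\mathbf G^\theta)^\circ$ is a torus, and $w$ has no eigenvalue 1 on $\mathbf S$.

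By Steinberg's theorem, $\theta$ stabilizes a Borel subgroup. It has finitely many fixed points on the unipotent radical, so it also stabilizes a maximal torus $\mathbf T$ of that Borel subgroup. Then $\mathbf T=C_{\mathbf G}(\mathbf S)$ is $\mathcal A$-stable. Put $T=\mathbf T^F$ and $T_0=T\cap L$.

**Lemma 6.2.** *Let $J<L$ be a commuting product of groups of Lie type in characteristic $p$, whose factors are permuted by $x$. Then $x$ normalizes each factor. Each factor is $A_1(2)$, ${}^2A_2(2)$, ${}^2B_2(2)$, $A_1(3)$ or $A_1(5)$. On $A_1(3)$ the element $x$ acts with order 2 or 4, and on $A_1(5)$ with order 2.*

*Proof.* If $x$ moved a factor, Lemma 5.4 would give an invariant $p$-subgroup. By (C1), a non-solvable factor is $A_1(4)$ or $A_1(5)$, with $x$ acting as a transposition. In the first case $x$ fixes a nontrivial $p$-element. Finally, an automorphism of $A_1(3)$ of odd order normalizes a Sylow 3-subgroup. ∎

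We apply this to the subgroups defined by proper $\mathcal A$-stable root subsystems, which we call *stable subsystems*.

**Case A: $\theta$ is an outer automorphism of $\mathbf G$.** The roots fixed by $\theta$ form a stable subsystem. For a diagram automorphism of order 2 it is $D_{l-1}$ in $D_l$ and $D_4$ in $E_6$. Both contradict Lemma 6.2.

For triality the subsystem is $A_2$, so $q=2$ and $\mathbf S^F$ has exponent 3. As $\theta^3\in\mathbf S^F$, we get $\theta^9=1$. But a semisimple automorphism in the triality coset with toral centralizer has order at least 12 [Ka, Ch. 8].

In type $A_l$ the subsystem is a product of $\dim\mathbf S$ copies of $A_1$. So $q\in\{2,3,5\}$ and $w=-1$ on $\mathbf S$. If $l\ge3$, the two end simple roots give a stable subsystem $A_1^2$ whose components $\theta$ interchanges. This contradicts Lemma 6.2.

Let $l=2$, so $q=3$ or $5$. If $\theta^2$ acts on the simple root spaces by $\xi$, then $\theta$ acts on the highest root space by $-\xi$. Both scalars differ from 1. So $q=3$, and $x$ acts on the highest root subgroup $J=SL_2(3)$ with order 4. The group $[T,x]$ is nontrivial and centralizes $J$. Thus two conjugates of $x$ in $JT\langle x\rangle$ act identically on $J$, which is impossible in type II.

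**Case B: $\theta\in\mathbf T$ and $k\ge2$.** The factors in Lemma 6.2 are defined over the prime field, so there is no nonempty stable subsystem.

Let $r\mid k$ be prime, and let $v\in\langle x\rangle$ have order $r$. If $v\in\langle\theta\rangle$, then $v$ is regular, so $r\ge h$. Otherwise $C_L(v)$ is a subfield subgroup, to which Lemma 6.2 applies. Hence $r\ge h$ in all cases, except for $L_3(4)$ and $Sz(8)$.

The group $Sz(8)$ gives case 3. In $L_3(4)$, the absence of stable subsystems forces $|T|=21$. Then $x$ inverts a group of order 7, contrary to Lemma 5.1.

*Suppose $r\ge5$.* Let $x_1\in\langle x\rangle$ act on $T$ as $\phi^{k/r}$, and put $Q_1=Q^{k/r}$. By Lemma 5.1, $x_1$ centralizes $[T_0,x_1]$, so this group has exponent dividing $r$. Since $|T:T_0|\le2^l$,
$$\Big(\frac{Q_1^r-1}{Q_1+1}\Big)^l\le|[T,x_1]|\le(2r)^l .$$
This fails for $Q_1\ge2$. It also fails for $Q_1=\sqrt3$ with $r\ge7$, and for $Q_1=\sqrt2$ with $r\ge13$. So $L=Sz(2^r)$ and $|C_T(x)|=5$. Then $|T|\le25$, which forces $r=5$ and $|T|=n=25$.

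Here $T\langle x\rangle$ is non-abelian of odd order and is normal in $N_{\bar G}(T)$. So Lemma 5.1 makes $\langle x\rangle$ normal in $N_{\bar G}(T)$. An element inverting $T$ must then invert $x$, which is impossible modulo $L$. The same argument excludes $L_2(8).3$ with $|T|=n=9$.

*Suppose $\mathbf G$ has type $A_2$ and $k$ is a power of 3.* Then $w$ has order 3 or 6. So $T\cong(q\mp1)^2$, and $x$ acts with order 3 on $N_L(\mathbf T)/T_0\cong S_3$. For $M=N_{\bar G}(\mathbf T)$, the group $N$ contains an element $b$ inducing a 3-cycle. Hence $N'$ contains $[T_0,b,b]$, the group of cubes in $T_0$.

The 2-part of $x$ lies in $T$, so only type I or type $A_4$ is possible. Thus $N'$ has exponent dividing 4. This gives $q\mp1\mid12$, which is impossible as $q$ is a cube.

*Suppose $\mathbf G=PGL_2$.* Now $\phi=-Q$ on $\mathbf T$, and $d=|[T,x]|=|(-Q)^k-1|/(Q+1)$. Take $M=N_{\bar G}(\mathbf T)$.

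In type II, all of $x^M$ acts in the same way on $T$, so $x^M=x^{T_0}$. Then $x$ commutes with an element inverting $\mathbf T$. So $\theta$ is an involution and $Q$ is odd. Moreover $d$ is $|x^M|$ or $2|x^M|$, and $|x^M|-1$ divides $k$. This forces $k=2$, $Q=7$ and $n=4$.

In type I, $|[T_0,x,x]|\le2$, so $d\mid4(Q+1)$. Apart from $L_2(8).3$, this gives $k=2$ and $Q\in\{3,5,9\}$.

Write $x=\phi_1y$, with $\phi_1$ an involutory field automorphism and $y\in T$. If $x^2$ is a square in $\mathbf T^\phi$, we can take $y\in\mathbf T^\phi$. Then $x$ acts on $L_2(Q)$ with order greater than 2. So $Q=3$ and $x$ is a 4-cycle in $S_6$, contrary to (C1).

Otherwise $Q\ne7$, $y$ is a non-square in $T$, and $y^2\in N$. For $Q=9$ the element $[y^2,x]$ has order 4, contrary to type I. For $Q=5$ and $n=4$, the element $x$ lies in a forbidden subgroup $13{:}4$. The remaining possibilities are in case 3.

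**Case C: $x\in T$.** Here $x$ is regular. Type $A_1$ gives case 2, so let $l\ge2$.

*Suppose $n$ is even.* The roots trivial on the involution of $\langle x\rangle$ span a subspace of codimension at most one. Lemma 6.2 gives $q\in\{3,5\}$ and $w=-1$. Every subsystem is then stable, so $l=2$.

The roots cannot all take the value $-1$ on $x$. Hence $q=3$, and $x$ acts with order 4 on some root subgroup $J$ of type $A_1(3)$. Only two Weyl conjugates of $x$ lie in $x^J$. For a third one $x'$, the classes $x^J$ and $x'^J$ contradict Lemma 5.2.

*So $n$ is odd.* A stable subsystem can now have only factors $A_1(2)$ and ${}^2A_2(2)$, and $w^3=-1$ on its span. We go through the types.

- **Untwisted $B_l,C_l,F_4,G_2$.** The long roots give a forbidden subsystem. For $p=2$, regard $C_l$ as $B_l$.
- **$D_l$ and ${}^2D_l$.** Here $w$ is a product of negative cycles. If there are several, omitting a shortest one gives $D_j$ with $j\ge3$, or $A_1(q^2)$. A single cycle stabilizes $A_{l-1}$ for odd $l$, and $D_{l/2}^2$ for even $l$. All are forbidden.
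- **$A_{\nu-1}$ and ${}^2A_{\nu-1}$.** In the linear case $w$ is a $\nu$-cycle. In the unitary case $-w$ has only odd cycles. If there are several, a proper union of cycles gives a forbidden unitary subgroup, except possibly for cycle type $(3,3)$, which gives $A_1(q^3)$. So $T$ is a Singer torus. Extension field subgroups show that $\nu$ is prime.

  If $x^\nu=1$, then $x\notin L$ and $x$ is conjugate to a monomial $\nu$-cycle. Its normal closure in the monomial group covers $A_\nu$. For $\nu=3$ it also contains the Sylow 3-subgroup of the diagonal torus, so its own Sylow 3-subgroups are non-abelian. Lemma 5.1 excludes both $\nu=3$ and $\nu\ge5$.
- **$E_6,{}^2E_6,E_7,E_8$.** Take $w'=\pm w$ in the Weyl group. The image of each $w'^d-1$ is spanned by roots. If the characteristic polynomial has two distinct irreducible factors, there is therefore a nonempty stable subsystem. Then $w'^6$ has a fixed vector, and the same remark forces $w'^6=1$. As $l\ge6$, some factor is repeated.

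  If a factor is repeated, every root lies in a stable subsystem. So $q=2$, $w^3=-1$ and $x^9=1$, contradicting $n\ge h\ge12$. Hence the polynomial is irreducible. The resulting torus in type $E_6$ lies in a subgroup of type $A_2(q^3)$ or ${}^2A_2(q^3)$. Only the listed tori of $E_8$ remain.
- **${}^3D_4$.** The unlisted anisotropic tori stabilize subsystems giving $A_1(q^3)$, $A_2(q)$ or ${}^2A_2(q)$. In the last case with $q=2$, the torus has exponent 3 and contains no regular element.
- **Suzuki and Ree groups.** All anisotropic tori of $Sz(q)$ are listed. The unlisted one in ${}^2G_2(q)$ normalizes $L_2(q)$. Those in ${}^2F_4(q)$ lie in $Sp_4(q)$, $Sz(q)^2$ or $SU_3(q)$ [Ml].

This proves Proposition 6.1. ∎

## 7. Elimination of the remaining classes

We return to $G$. The preimage of the cyclic group $C_{\bar G}(\bar x)$ is abelian. So $X\to\bar X$ is bijective, and $\dim V_x=1$ because $V$ is simple.

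### 7.1. The scalar $\lambda$ is $-1$

Lemma 3.4(d) covers case 1 with $p\ge11$, the group $Sz(8).3$, case 4 except for $\nu=3$, case 5, and case 6 except for $n=15$.

For $n=15$ in $J_1$, apply Lemma 3.4(b) to two pairs of mutually inverse conjugates in $\langle\bar x\rangle$. For $M_{10}$ and $L_2(25).2_3$, apply Lemma 3.4(a) to the conjugates $\bar x^3$ and $\bar x^7$ respectively.

In case 2 with $q\ge7$, double counting shows that an involution of $L$ inverts at least $(q-1)/2\ge3$ nonsplit tori. For $q=5$, Lemma 5.2 applied to $A_4$ excludes $n=3$. A transposition of $S_5$ inverts three cyclic subgroups of order 6. So Lemma 3.4(e) applies with $r=2$ and $k\ge3$.

For $n=5$ in $L_2(5)$ it applies with $k=2$. Here $\lambda$ cannot have order 3, by Lemma 3.4(a).

There remain the Singer tori with $\nu=3$, including the one in $L_3(2)\cong L_2(7)$. Since $3\nmid|T_0|$, Lemma 3.4(a) again excludes order 3. An element of order 3 in $N_L(T)$ permutes three conjugates of $x$ with central product. It is inverted by an element of $L$, which lies outside the odd-order group $N_L(T)$. So Lemma 3.4(e) applies with $r=3$ and $k\ge2$.

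Thus $\lambda=-1$ in every case. If $n$ is odd, put $x_0=-x$, which has order $n$. By Lemma 3.4(c),
$$x_0^{e^2}\in G'\quad\text{whenever $e$ distinct commuting elements of $X$ have central product.}\tag{7.1}$$
For odd $n$, (C2) shows that $(*)$ holds as soon as $\bar y$ and $\bar z$ do not commute.

### 7.2. Classes excluded by Lemma 4.2(a)

We need an involution $\bar t\in L$ with $\bar z\bar t\in\bar X$ that satisfies $(*)$. For odd $n$, condition $(*)$ is automatic. Let $x\in X$ lift $\bar z\bar t$, and put $t=z^{-1}x\in G'$ and $y=tz$.

The Schur multipliers below have prime-power order, except for $L_2(9)$. There (C1) excludes $n=5$, so $n$ is even and $\zeta^{3n}=1$. Thus the condition on $\zeta$ always holds.

**Case 2 with $q$ odd and $n\ge5$.** For an irreducible $z\in GL_2(q)$, the values $\operatorname{tr}t$ and $\operatorname{tr}(zt)$ can be prescribed arbitrarily with $t\in SL_2(q)$. Indeed, they determine the component of $t$ in $\mathbb F_q[z]$. On the orthogonal complement the determinant is a multiple of the norm form, so it takes every value.

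Take $\operatorname{tr}t=0$ and $\operatorname{tr}(zt)=\operatorname{tr}z$. If $(*)$ failed, $\bar y$ would lie in the torus of $\bar z$. Then $\bar y=\bar z^{-1}$ and $n=4$.

**Case 5.** Take $\bar z=(1,2,\dots,p)$ and $\bar t=(2\,5)(4\,p)$. Then $\bar z\bar t=(5,3,4,1,2,6,\dots,p)$, which is conjugate to $\bar z$ by an even permutation.

For the other groups we count. Put $c=|C_L(\bar z)|$, and fix an involution $t_0\in L$. The number of $\bar t\in t_0^L$ with $\bar z\bar t\in\bar X$ is
$$\frac{|t_0^L|}{c}\sum_\chi|\tilde\chi(\bar z)|^2\,\frac{\chi(t_0)}{\chi(1)},\qquad\text{where }\sum_\chi|\tilde\chi(\bar z)|^2=c.\tag{7.2}$$
Here $\chi$ runs over the $\bar z$-invariant irreducible characters of $L$, and $\tilde\chi$ is an extension to $\bar G$.

**Case 4 with $p$ odd.** We use Gow's argument [Go]. Every character other than the Steinberg character lies in the principal $p$-block [Hu]. For these characters, $|t_0^L|\chi(t_0)/\chi(1)\equiv|t_0^L|\equiv0$ modulo a prime above $p$. The Steinberg term is prime to $p$. So (7.2) is nonzero.

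**Suzuki groups, including $Sz(8).3$.** By the table in [Su], $\chi(t_0)/\chi(1)\ge-1/(q-1)$. So (7.2) is positive when $c<q$. When $c=q+\sqrt{2q}+1$, only the two cuspidal unipotent characters contribute negatively. The sum is then at least $1-2/(q-1)>0$.

**$M_{10}$ and $L_2(25).2_3$.** Here $c$ is 4 or 6, and $\chi(t_0)/\chi(1)\ge-2/(q+1)$. So (7.2) exceeds 4. If $(*)$ fails, then $\bar y$ normalizes $\mathbf T$. The order of $\bar y^2$ does not divide $Q-1$, so $\bar y$ acts on $T$ as $\bar z$ does. Then $\bar t$ is the unique involution of $T$. Hence some solution satisfies $(*)$.

### 7.3. Classes excluded by Lemma 4.2(b)

We need non-commuting $x_0,y_0\in-X$ with $x_0y_0=z_0^j$, where $j$ is prime to $n$ and $j\not\equiv-1,-2$. Apply (7.1) to an orbit of conjugates in $\langle\bar x\rangle$. It shows that $x_0\in G'$ in the cases below. For Singer tori we use this only for the $\nu'$-part of $x_0$.

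**Case 1.** Up to an automorphism, the class of $x_0$ contains $\begin{pmatrix}1&1\\0&1\end{pmatrix}$ and $\begin{pmatrix}1&0\\-1&1\end{pmatrix}$. These satisfy the braid relation, and their product has cube $-1$ in $SL_2(p)$. By (4.1) and Lemma 3.3(a), $G'=L_2(p)$.

Now replace the second matrix by its conjugate $y_0=\begin{pmatrix}1&0\\-4&1\end{pmatrix}$. In $L_2(p)$ the product $x_0y_0$ is conjugate to $x_0^{-1}$, hence to $x_0^{-4}$. Take $j=-4$.

**Case 6.** Take $j=1$, and put $\varepsilon=\sum_{1\ne\chi\in\operatorname{Irr}G'}|\chi(x_0)|^3/\chi(1)$. There are at least $(1-\varepsilon)|G'|/|C_{G'}(x_0)|^2$ solutions, of which at most $|C_{G'}(x_0)|$ commute. In all these groups it suffices to show $\varepsilon<0.8$.

Let $d$ be the least nontrivial character degree of $G'$. Then $\varepsilon\le|Z(G')|c^{3/2}/d$. This suffices for five of the groups:

| $L$ | $J_4$ | $Ly$ | $Fi_{24}'$ | $\mathbb B$ | $\mathbb M$ |
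|---|---|---|---|---|---|
| upper bound for $c$ | 43 | 67 | 29 | 47 | 94 |
| lower bound for $d$ | 1333 | 2480 | 783 | 4371 | 196883 |
| order of multiplier | 1 | 1 | 3 | 2 | 1 |

In $M_{23}$ the nonzero values of nontrivial characters are ten values $\pm1$, in degrees at least 22, and two of modulus $\sqrt6$, in degree 770.

In $J_1$ we have $d=56$. For $n=15$, all values have modulus less than 2, so $\varepsilon\le14\cdot2/56$. For $n=19$, there are five values $\pm1$ and three of modulus less than 3, the latter in degree 120. In each case $\varepsilon<0.8$.

**Characteristic 2: case 2 with $n\ge5$, and case 4 except Suzuki groups.** We choose $j$ so that, in addition, $\bar z^j$ is not conjugate to $\bar z^2$. In case 2 take $j=1$.

In case 4, the exponents $i$ with $\bar z^i\in\bar X$ form a subgroup of $(\mathbb Z/n)^\times$ of order at least 3. A suitable $j$ exists if this subgroup is proper.

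- For Singer tori it has odd order $\nu$. We apply this to the $\nu'$-part of $\bar z$, and also require $j\equiv2$ modulo a large power of $\nu$.
- For ${}^3D_4$ and ${}^2F_4$ it has order 4 and 12, and every prime dividing $n$ is $1$ modulo 12. The only exception is $n=13$ in ${}^2F_4(q)$. Then $\bar z$ lies in ${}^2F_4(2)'$, contrary to (C1).
- For $E_8$ it is cyclic of order at most 30, and $n\ge30$. The only possible exception is $n=31$. But $q$ has order at least 15 modulo $n$, whereas 2 has order 5 modulo 31.

For Singer tori let $\hat G$ be $GL_\nu(q)$ or $GU_\nu(q)$. Choose a lift $\hat z$ whose $\nu'$-part has determinant 1, so that $\det\hat z^{j-2}=1$. Otherwise let $\hat G=L$ and $\hat z=\bar z$. The number of factorizations of $\hat z^j$ into two conjugates of $\hat z$ is
$$\frac1{|C_{\hat G}(\hat z)|^2}\sum_\chi\frac{|\hat G|}{\chi(1)}\,\chi(\hat z)^2\chi(\hat z^{-j}).$$
As in [Go], only characters of 2-defect zero contribute modulo 2. They are the twists of the Steinberg character. There is an odd number of them, and each contributes the same odd amount. So the number of factorizations is odd.

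Commuting factorizations are paired off by interchanging the factors. None has equal factors, by the choice of $j$. Hence a non-commuting factorization $\hat x\hat y=\hat z^j$ exists.

It transfers to $G$. Outside the Singer case, $G'=L$. In the Singer case $G'$ is a quotient of $\hat G'$. The only possible exception is $L_3(4)$. There (C1) excludes $n=7$, while an element of order 21 acts without fixed points on the 2-part of the multiplier, so that part cannot be central in $G$.

Under $\hat G'\to G'$, the product of commutators $\hat x\hat y\hat z^{-2}$ maps to $x_0y_0z_0^{-2}$. The $\nu'$-element $\hat z^{j-2}$ maps to $z_0^{j-2}$. Thus $x_0y_0=z_0^j$.

### 7.4. Case 2 with $n=3$ or $4$

If $n=3$ and $q$ is odd, then $\bar x$ is real and lies in $A_4$, contrary to Lemma 5.2. Applying (C1) to subfield subgroups leaves three families:

- $n=3$ and $q=2^f$, with $f$ an odd prime;
- $n=4$ and $q=3^f$, with $f$ an odd prime;
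- $n=4$ and $q=p\ge7$.

We use Lemma 4.3. We claim that $(-h)^m=1$ whenever $h\in xG'$ has order $m$ modulo $Z$, provided $m$ is even when $n=4$. For $n=3$ this follows from $x_0\in G'=L$.

For $n=4$ we have $x^4=1$. Let $x'\in X$ lift $\bar x^{-1}$. Lemma 3.4(c) gives $xx'=\pm1$. So $x^{-1}x'$ is a non-central involution of $G'$, and $G'=L$. Hence $Z$ embeds in $G/G'$, whose order divides 4. Apply (4.1) and Lemma 3.3(a) to two non-commuting 4-cycles in a subgroup $S_4$. We get $(xy)^3=1$, so $x^2\in G'$. Thus $h^m\in Z\cap G'=1$, proving the claim.

Represent $X$ by matrices of determinant 1 and trace $a$, where $a=1$ for $n=3$ and $a^2=2$ for $n=4$. As in §7.2, for any $v\in a\mathbb F_q$ there is $u\in SL_2(q)$ with trace $-1$ such that $h=u^{-1}x$ has trace $v$. In the triple $(x_1,x_2,x_3)$ of Lemma 4.3, all three products $x_ix_j$ have trace
$$\xi_0=1-v(a+v).$$
In the choices below, $m>2$ and $\xi_0\ne a^2-2$. So $h$ lies outside the torus of $x$, and the lemma applies.

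Suppose a pair has $\xi=\operatorname{tr}(x_1x_2)\notin\{2,a^2-2\}$. Then it is irreducible, and conjugation by the traceless matrix $t=x_1-x_2^{-1}$ interchanges its entries. Normalize $\det t=1$. Then $\sigma$ acts on the pair as conjugation by $b=x_1t^{-1}$, and $(\operatorname{tr}b)^2=2-\xi$. So its length $\ell(\xi)$ is the order of $b$ in $PGL_2$.

Different values of $\xi$ belong to different cusps. We find values in the orbit whose lengths add up to more than $2m$.

**The case $q=p\ge7$.** Take $v=a$, so that $m=4$ and $\xi_0=-3$. The orbit also contains the value
$$\operatorname{tr}(x_1x_2x_1^{-1}x_3)=a^2+a\operatorname{tr}(h^3)-\xi_0^2-\xi_0=-6 .$$
The corresponding values of $(\operatorname{tr}b)^2$ are 5 and 8. For $p\ge11$ both lengths are at least 5. For $p=7$ they are 8 and 3. The sum exceeds 8.

**The case $q=p^f$, $p\in\{2,3\}$.** Let $r$ be the least prime greater than 3 dividing $q^2-1$. Then $r\equiv1\pmod{2f}$, and $\ell(\xi)\ge r\ge7$ for every $\xi\notin\mathbb F_p$. Since $f$ is odd, $v\notin a\mathbb F_p$ implies $\xi_0\notin\mathbb F_p$.

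For such $v$, the orbit contains the values
$$\operatorname{tr}(b^ix_2b^{-i}x_3)=C_0+C_1\omega^i+C_2\omega^{-i},$$
where $\omega$ has order $\ell(\xi_0)$. If $C_1=C_2=0$, then $x_3$ would commute with $x_1x_2$, hence with $h^3$, which is excluded. So at least $\ell(\xi_0)/2$ distinct values occur.

- If $p=2$, choose $v$ with $m=r$. At least four values occur, and at least two lie outside $\mathbb F_2$. The sum exceeds $2r$.
- If $p=3$ and $f\ge7$, then $r\ge23$. Choose $v$ with $m\in\{2r,4r\}$. At least nine values outside $\mathbb F_3$ occur, and $9r>2m$.
- If $q=27$ or $243$, then $\xi_0=(v/a-1)^2$ can be any square. For $(q-3)/4$ nonzero squares, none in $\mathbb F_3$, the element $2-\xi_0$ is a non-square. For these, $b\notin L$, so $\ell(\xi_0)=q\pm1$, apart from at most five values of length 22 when $q=243$. Choose $\xi_0$ with length $q\pm1$. The sum is at least $7(q-7)/2>2(q+1)\ge2m$.

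Each case contradicts Lemma 4.3. This proves Theorem 1. ∎

## 8. Proofs of the corollaries

**Corollary 2.** By [AFGV1, Lemma 1.4], it suffices to show that $\dim\mathcal B(V)=\infty$ for every simple Yetter–Drinfeld module $V$. If the support is $\{1\}$, then $\mathcal B(V)$ is a symmetric algebra. Otherwise let $x$ be in the support, and let $L$ be the socle of $G$. Then $x^L$ is a generating class of $L\langle x\rangle$. If $\mathcal B(V)$ were finite-dimensional, Theorem 1 would give $L\langle x\rangle\cong S_5$, hence $G\cong S_5$. ∎

**Corollary 3.** The algebra $\Lambda_w(X)$ is the Nichols algebra of $X$ with constant cocycle $-1$. It is realized over the subgroup of $\langle X\rangle\times\{\pm1\}$ generated by the class $X\times\{-1\}$. Theorem 1 and (Q2) leave only the nine racks listed. All nine are known to give finite-dimensional algebras [GHV, AHV]. ∎
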